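\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Push}{Push}

\begin{document}

\title{Lagrangian spheres, ball packings and the symplectic mapping class group of blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}
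\maketitle

\begin{abstract}
\noindent We classify Lagrangian spheres up to Hamiltonian isotopy, and compute the symplectic mapping class group, for every symplectic $4$-manifold with Kodaira dimension $\kappa=-\infty$ and $b_1\geq4$. The symplectic form and the Euler number are arbitrary. The answers are given by arcs and braids on the base of the ruling. The method also applies when $\kappa\geq 0$, $b^+=1$ and $b_1=0$, under a bound on the blow-up sizes which is vacuous for $\kappa=2$. There we show that Lagrangian spheres in a binary class are Hamiltonian isotopic if and only if they are homotopic, and we determine how the symplectic mapping class group changes under blowing up.
\end{abstract}

\tableofcontents

\section{Introduction}

For a symplectic $4$-manifold with $\kappa=-\infty$, Li and Wu \cite{LW} determined which homology classes contain Lagrangian spheres. They also showed that Dehn twists account for the whole action of the symplectomorphism group on $H_2$. Two questions remain. Which spheres in a given class are Hamiltonian isotopic? What is the rest of the symplectic mapping class group?

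Most of the known answers concern rational manifolds. Hind \cite{Hind} proved Hamiltonian uniqueness in $S^2\times S^2$. This was extended to Euler number at most $7$ by Evans \cite{Ev1}, Li--Wu \cite{LW} and Borman--Li--Wu \cite{BLW}, and it fails beyond that range by work of Seidel \cite{Sei}. Evans \cite{Ev2} computed the symplectic Torelli group of the Del Pezzo surfaces of degree at least $4$. Li--Li--Wu \cite{LLW} treated rational manifolds with $c_1\cdot[\omega]>0$ of types $\mathbb A$ and $\mathbb D$. For irrational ruled manifolds there are results of McDuff \cite{Mc3} in the minimal case, of Buse--Li \cite{BL} on stability after blowing up, and of Shevchishin--Smirnov \cite{ShS} over the torus. When $\kappa\geq0$ we know of no earlier classification of the Lagrangian spheres in a class which contains one.

We consider the following manifolds. Let $(X,\omega)$ be closed, connected and minimal, with canonical class $K$. Let $M$ be its blow-up along a symplectic embedding $\iota_0$ of disjoint balls of capacities $c_1\geq\dots\geq c_n$, with exceptional classes $E_1,\dots,E_n$.

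\begin{definition}\label{types}
$M$ has \emph{type (R)} if $X$ is a sphere bundle over a surface $\Sigma$ of genus $g\geq2$, the fibre class $F$ has area $1$, and $c_1\leq\frac12$. In this case $k$ is the number of $c_i$ equal to $\frac12$, and we mark $k$ points $p_1,\dots,p_k$ on $\Sigma$.

$M$ has \emph{type (N)} if $\kappa(X)\geq0$, $b^+=1$, $b_1=0$, and $c_1<\omega(A)$ for every $A\in H_2(X;\ZZ)$ with $A^2=K\cdot A=0$ and $\omega(A)>0$.
\end{definition}

After scaling, every manifold with $\kappa=-\infty$ and $b_1\geq4$ has type (R): its exceptional classes come in pairs $\{E,F-E\}$, and one blows down a class of least area from each pair. The size condition in type (N) is vacuous when $\kappa=2$, by the light cone lemma.

In type (R), the classes of Lagrangian spheres are those of zero area among $\pm(E_i-E_j)$ and $\pm(F-E_i-E_j)$ \cite[Theorem 1.4 and \S4.2]{LW}. A class $F-E_i-E_j$ of zero area becomes \emph{binary}, that is, a difference of two of the $E$'s, when we blow down $F-E_i$ instead of $E_i$. Our first theorem therefore covers all Lagrangian spheres in these manifolds.

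\begin{theorem}\label{Rspheres}
Let $M$ have type (R), and let $c_i=c_j$ with $i\neq j$.
\begin{enumerate}
\item If $c_i<\frac12$, two Lagrangian spheres in the class $E_i-E_j$ are Hamiltonian isotopic if and only if they are homotopic. The isotopy classes form a torsor over $\pi_1(\Sigma)$.
\item If $c_i=\frac12$, the Hamiltonian isotopy classes of Lagrangian spheres in the class $E_i-E_j$ are in natural bijection with the isotopy classes of embedded arcs in $\Sigma$ which join $p_i$ to $p_j$ and avoid the other marked points.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Nspheres}
Let $M$ have type (N), and let $c_i=c_j$ with $i\ne j$. Two Lagrangian spheres in the class $E_i-E_j$ are Hamiltonian isotopic if and only if they are homotopic. The isotopy classes form a torsor over $\pi_1(M)$.
\end{theorem}

For example, in any blow-up of the Barlow surface a binary class of zero area contains exactly one Lagrangian sphere up to Hamiltonian isotopy. For a small blow-up of an Enriques surface there are exactly two. If $X$ is aspherical, as a fake projective plane is, every Lagrangian sphere in $M$ is binary, and Theorem \ref{Nspheres} classifies them all.

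We turn to mapping class groups. Write $\Gamma(M)$ for the group of components of the group of symplectomorphisms acting trivially on $H_2(M;\ZZ)$, and $P_k(\Sigma)$ for the pure braid group.

\begin{theorem}\label{Rgroup}
Let $M$ have type (R), and let $W$ be the finite group generated by the reflections in classes of Lagrangian spheres. The actions on $\pi_1$ and $H_2$ give a surjection
\[\pi_0\Symp(M)\longrightarrow\Mod(\Sigma)\times W\]
whose kernel is isomorphic to
\[P_k(\Sigma)\times\pi_1(\Sigma)^{n-k}\times H^1(\Sigma;\ZZ/2).\]
\end{theorem}

\begin{theorem}\label{Ngroup}
If $M$ has type (N), there is an exact sequence
\[1\to\pi_1(X)^n\to\Gamma(M)\to\Gamma(X)\to1.\]
\end{theorem}

The proofs rest on spaces of embeddings. McDuff \cite{Mc2} showed that spaces of ball packings are connected in this setting. We compute their fundamental groups in Section \ref{packings}. In Section \ref{spheres} we show that every binary Lagrangian sphere arises from an embedded ellipsoid containing two of the balls. Comparing the two embedding spaces then shows that any two such spheres differ by pushing one ball around a loop.

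The passage between balls and blow-ups comes from McDuff--Polterovich \cite{MP} and Lalonde--Pinsonnault \cite{LP}. The comparison with configuration spaces is modelled on the work of Anjos--K\k{e}dra--Pinsonnault \cite{AKP} for $\CC P^2$. The use of symplectic cuts to study Lagrangian spheres follows \cite{LW,BLW}. In place of inflation in families we use Sullivan's duality \cite{Sul} between taming forms and positive currents.

Our results do not cover rational manifolds or ruled manifolds over the torus. When $\kappa\geq0$ they do not determine $\Gamma(X)$, nor the spheres in non-binary classes. We return to these limits in Section \ref{remarks}.

\medskip\noindent\emph{Conventions.} Embeddings of a closed domain are germs along it. In a compact family, ``near'' refers to a neighbourhood independent of the parameter. A map is $q$-connected if its relative homotopy vanishes in degrees at most $q$. We identify $H_2$ with $H^2$, and put $a=[\omega]$ and $d(A)=\frac12(A^2-K\cdot A)$.

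\section{Curves and currents when $b^+=1$}\label{curves}

\subsection{Weighted blow-ups}

For $w\in\{1,2\}$ and $z\in\CC^2$, put
\[s\cdot z=(sz_1,s^wz_2),\qquad \ell=\tfrac{\pi}{w}|z_1|^2+\pi|z_2|^2,\qquad \rho=|z_1|^{2w}+|z_2|^2 .\]
The domain $D(w,\lambda)=\{\ell\leq\lambda\}$ is the ball $B(\lambda)$ if $w=1$, and the ellipsoid $E(2\lambda,\lambda)$ if $w=2$. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that the standard form is $\omega_0=dd^c(\pi|z|^2)$.

We consider disjoint unions $D=\coprod D(w_i,\lambda_i)$, of volume less than that of $X$, of two kinds.
\begin{itemize}
\item \emph{First kind:} all $w_i=1$, and the $\lambda_i$ satisfy the bound on $c_1$ in Definition \ref{types}.
\item \emph{Second kind:} exactly one $w_i$ equals $2$, and in type (R) all $\lambda_i<1$.
\end{itemize}
Fix a smooth oriented embedding of $D$ in $X$, and let $P$ be the set of centres. The word \emph{standard} refers to the resulting coordinates.

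Let $\pi:Y\to X$ be the complex blow-up at $P$, followed, at a centre with $w=2$, by the blow-up of the direction of the $z_1$-axis. The exceptional divisor $Z$ consists of $(-1)$-spheres and, for the second kind, one $(-2)$-sphere $S$. The map $[z_1^w:z_2]$ extends holomorphically over $Z$. It has degree one on the $(-1)$-sphere and is constant on $S$. Thus $dd^c\log\rho$ extends smoothly over $Z$.

Let $H_i$ be the sum of the $w_i$ total exceptional classes over the $i$-th centre, and put $a_\lambda=a-\sum\lambda_iH_i$. The volume condition says that $a_\lambda^2>0$. Moreover $a_\lambda\cdot S=0$, and $a_\lambda$ is positive on the other components of $Z$.

In this section every $J$ on $X$ is standard near $P$. It is tamed by a symplectic form with canonical class $K$, whose class lies in the same half of the positive cone as $a$. Such a $J$ lifts to $Y$, where it is tamed by a small blow-up form. In type (R) the $J$-spheres in the class $F$ are the fibres of a smooth fibration of $X$, depending continuously on $J$ \cite{Mc1,LM}.

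\subsection{Generic families}

Let $J_t$ be a family with $q\leq2$ real parameters, standard on a fixed union $U$ of small balls about $P$. Fix distinct points $x_1,x_2,\dots$ outside $\overline U$. For an irreducible curve $C$ let $\delta(C)\geq0$ be the difference between its arithmetic and geometric genus. Its Fredholm index is $2d(C)-2\delta(C)$.

Every closed curve not contained in $Z$ leaves $\pi^{-1}(\overline U)$. By the usual transversality theory \cite{MS,Wen}, an arbitrarily small perturbation outside $U$ therefore achieves the following.

\medskip\noindent\textbf{(G)} If distinct irreducible $J_t$-curves $C_1,\dots,C_s$ in $Y$, none contained in $Z$, pass together through $N$ of the points $x_j$, then
\[\sum_i\bigl(d(C_i)-\delta(C_i)\bigr)\geq N-\tfrac q2 .\]

We call such a family \emph{generic}. Every irreducible curve of a member has $d\geq-1$, and apart from $S$ at most one has $d=-1$.

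\begin{lemma}\label{negative}
Let $J$ belong to a generic family. Then $Y$ has only finitely many irreducible $J$-curves of negative square.

Suppose also that $D$ is of the first kind or $q\leq1$. In type (R) suppose that the centres with $\lambda_i\geq\frac12$ lie in distinct fibres. Then $a_\lambda\cdot C>0$ for every such curve $C\neq S$.
\end{lemma}

\begin{proof}
Let $C\not\subset Z$ have negative square and geometric genus $h$. By (G), $K\cdot C\leq h-1+\lfloor q/2\rfloor$. By adjunction, $C$ is an embedded $(-1)$-sphere or, if $q=2$, an embedded $(-2)$-sphere or $(-1)$-torus. The last two have $d=-1$, and $Y$ has finitely many exceptional classes. This proves finiteness.

Let $\bar C$ be the image of $C$ in $X$. In type (R) it has degree zero over $\Sigma$, since $h\leq1<g$, so it is a fibre. Then $a_\lambda\cdot C$ is $1-\lambda_i$ or, only if $q=2$, $1-\lambda_i-\lambda_j$. Both are positive under our assumptions.

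In type (N), write $K\cdot C=K\cdot\bar C+m$, where $m\geq0$ is the total multiplicity of $C$ at the blown-up points. If $m=0$ then $a_\lambda\cdot C=a\cdot\bar C>0$. Suppose $m\geq1$, so that $K\cdot\bar C\leq h-m\leq0$. Adjunction and the minimality of $X$ give $\bar C^2\geq0$. Since $K^2\geq0$ and $K\cdot a\geq0$, the light cone lemma gives $K\cdot\bar C\geq0$. Hence $q=2$, $h=m=1$ and $K\cdot\bar C=\bar C^2=0$. Then $a_\lambda\cdot C=\omega(\bar C)-\lambda_i$, which is positive by Definition \ref{types}.
\end{proof}

A \emph{positive current} is the functional on $2$-forms given by a positive measure on the bundle of $J$-complex tangent lines. It is \emph{closed} if it vanishes on exact forms. The next lemma is the part of inflation that we need; compare \cite{Mc2,CPP}.

\begin{lemma}\label{thom}
If $C$ is an embedded $J$-curve with $C^2>0$ and $T$ is a closed positive current, then $C\cdot T\geq0$.
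\end{lemma}

\begin{proof}
Identify a neighbourhood of $C$ with a disc bundle of radius $r_0$ in its normal bundle, complex linearly along $C$. Choose a unitary connection whose global angular form $\psi$ satisfies $d\psi=-\kappa$, where $\kappa$ is the pull-back of a positive area form on $C$. Let $\chi(r)$ increase from $-1$ near $0$ to $0$ near $r_0$, with $r\chi'\leq\eta$. Both $r_0$ and $\eta$ can be taken arbitrarily small. The form
\[\tau=d(\chi\psi)=\chi'\,dr\wedge\psi-\chi\kappa\]
is dual to $C$.

We have $2\pi r\,dr\wedge\psi=\frac i2\varphi\wedge\bar\varphi$, where $\varphi$ is the vertical projection of the connection. The $J$-antilinear part of $\varphi$ is $O(r)$. So on complex lines $r^{-1}dr\wedge\psi\geq-O(1)$, and likewise $\kappa\geq-O(r)$. Thus $T(\tau)\geq-O(\eta+r_0)$.
\end{proof}

\begin{prop}\label{nef}
Let $J$ belong to a generic family. Let $b\in H^2(Y;\RR)$ satisfy $b^2>0$, $b\cdot a>0$, and $b\cdot C\geq0$ for all irreducible $J$-curves $C$ of negative square. Then $b\cdot T\geq0$ for every closed positive current $T$ on $Y$.
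\end{prop}

\begin{proof}
Add to $b$ a small multiple of a taming class and approximate by a rational class. As there are finitely many negative curves, we may thus assume that $b$ is integral and positive on all of them. By the light cone lemma it is then positive on every $J$-curve, and hence on every exceptional class.

Put $e=mb$ with $m\geq12$ large. Then $d(e)>0$, and the Gromov--Taubes invariant of $e$ is its wall-crossing number \cite{Tau,LL1,LL2}. This number is $\pm1$ in type (N) and $\pm(1+e\cdot F)^g$ in type (R), so it is not zero. By compactness, any $d(e)$ points lie on a $J$-holomorphic cycle $\sum m_iC_i$ in the class $e$.

Take the points among the $x_j$. By (G), allowing $-1$ for $S$, the number $\Delta=d(e)-\sum d(C_i)$ is at most $2$. On the other hand $K\cdot C_i\leq C_i^2+2$, so
\begin{align*}
2\Delta&=\sum\bigl(m_i\,e\cdot C_i-C_i^2-(m_i-1)K\cdot C_i\bigr)\\
&\geq\sum\bigl(m_i\,[(e-C_i)\cdot C_i-2]+2\bigr).
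\end{align*}
Suppose the cycle is not a single curve of multiplicity one. Then $x=e\cdot C_i$ and $y=e\cdot(e-C_i)$ are both at least $m$. The Hodge index inequality $C_i^2\leq x^2/e^2$ gives
\[(e-C_i)\cdot C_i\geq\frac{xy}{x+y}\geq\frac m2 .\]
Hence $2\Delta\geq m/2\geq6$, a contradiction. So the cycle is one irreducible curve.

Apply this to two disjoint sets of $d(e)$ points. By (G) the two curves are distinct, and the sum of their $\delta$'s is at most $1$. One of them is therefore embedded, and Lemma \ref{thom} applies.
\end{proof}

\subsection{Taming forms with a prescribed germ}

\begin{lemma}\label{duality}
Let $\alpha$ be a closed $2$-form on $X\setminus P$ which near $P$ is K\"ahler and bounded below by the standard form. Suppose that $\int_{X\setminus P}\alpha\wedge T>0$ for every non-zero closed positive current $T$ on $X$. Then $\alpha+d\beta$ tames $J$ on $X\setminus P$, for some $1$-form $\beta$ with compact support in $X\setminus P$.
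\end{lemma}

For $P=\emptyset$ this is Sullivan's criterion \cite{Sul}.

\begin{proof}
Choose a $2$-form $\eta$ on $X\setminus P$ which is positive on complex lines and equals $\alpha$ near $P$. Let $X_\nu$ be the complement of the open balls of radius $1/\nu$ about $P$. Suppose there is no $\beta$. By the Hahn--Banach theorem there are positive currents $T_\nu$, supported in $X_\nu$ and closed in its interior, with $T_\nu(\eta)=1$ and $T_\nu(\alpha)\leq0$.

A subsequence converges weakly on $X\setminus P$ to a closed positive current $T$ with $T(\eta)\leq1$. Since $\alpha-\eta$ has compact support, $T(\alpha-\eta)\leq-1$. Thus $T\neq0$ and $T(\alpha)\leq0$. Near $P$ the structure is integrable and $T$ has finite mass. By the Skoda--El Mir theorem \cite{Dem}, the extension of $T$ by zero is closed. This contradicts the hypothesis.
\end{proof}

We also need a way to rescale a domain without changing $J$.

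\begin{lemma}\label{radial}
Let $\theta$ be a smooth positive non-decreasing function, constant near $0$. Then $\Psi(z)=\theta(\ell(z))\cdot z$ is a diffeomorphism onto its image, and $\Psi_*\omega_0$ is K\"ahler.
\end{lemma}

\begin{proof}
At $z\neq0$, split the tangent space into the complex line spanned by $\nabla\ell$ and its orthogonal complement. The gradient is a positive multiple of the generator of the dilations $s\cdot z$. So $d\Psi$ is the derivative of a holomorphic dilation, composed with a map which stretches $\nabla\ell$ and fixes $i\nabla\ell$ and the complement. The pulled-back complex structure is therefore compatible with $\omega_0$.
\end{proof}

\section{Spaces of packings}\label{packings}

Let $\Emb(D)$ be the space of symplectic embeddings of $D$ in $(X,\omega)$. Let $\cE(D)$ be the space of pairs $(\iota,J)$, where $J$ is $\omega$-tame and $\iota\in\Emb(D)$ is $J$-holomorphic. Forgetting $J$ is a weak equivalence $\cE(D)\to\Emb(D)$.

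Let $\cY$ be the space of pairs $(J,f)$. Here $J$ is $\omega$-tame and $f$ is a collection of complex frames at distinct points, one for each component of $D$. In type (R) we require the points with $\lambda_i\geq\frac12$ to lie in distinct $J$-fibres.

Taking derivatives at the centres defines a map $\cE(D)\to\cY$. Indeed, by monotonicity a fibre through two centres has area greater than $\lambda_i+\lambda_j$.

\begin{theorem}\label{packing}
The map $\cE(D)\to\cY$ is $2$-connected if $D$ is of the first kind, and $1$-connected if $D$ is of the second kind.
\end{theorem}

\begin{proof}
\emph{Step 1: fixing the domain.} Let $\cS$ be the space of symplectic forms isotopic to $\omega$. Use the fixed smooth copy of $D$ from Section \ref{curves}. For $0<s\leq1$ let $\omega^s$ be the image of $\omega_0$ under the dilation $D\to s\cdot D$.

Let $\cP(s)$ be the space of $J$ which are standard near $s\cdot D$ and are tamed by a form in $\cS$ equal to $\omega^s$ near $s\cdot D$. Let $\cP$ be the space of $J$ which are tamed by a form in $\cS$, are standard at the points of $P$, and satisfy the condition on fibres. Then $\cP(s)\subset\cP$.

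Allow $\omega$ to vary in $\cS$ in the definitions of $\cE(D)$ and $\cY$. The resulting spaces $\mathbf E$ and $\mathbf Y$ carry actions of $\Diff_0(X)$. By Moser's theorem they fibre over $\cS$, with fibres $\cE(D)$ and $\cY$.

They also fibre, respectively, over the smooth oriented embeddings of $D$ and over the oriented real frames at distinct points. These two bases are weakly equivalent. Since taming is a convex condition, the fibres are weakly equivalent to $\cP(1)$ and $\cP$. It is therefore enough to prove that the inclusion $\cP(1)\subset\cP$ has the stated connectivity.

\medskip\noindent\emph{Step 2: the inclusions $\cP(1)\subset\cP(s)$ are weak equivalences.} Apply Lemma \ref{radial} with $\theta$ equal to a constant less than $1$ near the domain, and to $1$ slightly outside it. This shows that $\cP(s')\subset\cP(s)$ whenever $s<s'$.

Choose an isotopy $\psi_u$ of $X$, $s\leq u\leq1$, with $\psi_1=\mathrm{id}$, which equals the dilation by $u$ near $D$. The maps $(\psi_u)_*:\cP(1)\to\cP(u)\subset\cP(s)$ form a homotopy from the inclusion to a homeomorphism.

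\medskip\noindent\emph{Step 3: perturbing a family.} Let $J_t$ be a map of pairs $(D^q,\partial D^q)\to(\cP,\cP(1))$, where $q\leq2$ for the first kind and $q\leq1$ for the second. Cutting off in small balls about $P$, we deform it relative to the boundary so that all $J_t$ are standard on a fixed neighbourhood $U$ of $P$.

This deformation is arbitrarily $C^0$-small, so it preserves tameness. It also preserves the condition on fibres. Otherwise, Gromov compactness for $C^0$-convergent structures \cite{IS} would give a fibre of some original $J_t$ through two of the distinguished centres. After a further small perturbation, the family is generic over the interior of $D^q$.

We claim that each interior $J=J_t$ lies in $\cP(s)$ for small $s$. Once $s\cdot D\subset U$ this condition is open in $t$, and it holds on the boundary. So one $s$ works for the whole family, and Step 2 finishes the proof.

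\medskip\noindent\emph{Step 4: a singular taming form.} Choose $\lambda''$ slightly larger than $\lambda$ and proportional to it. By Lemma \ref{negative} and Proposition \ref{nef}, $a_{\lambda''}$ is non-negative on closed positive currents on $Y$. Let $\lambda'$ be the midpoint of $\lambda$ and $\lambda''$. Choose a smooth closed form $\alpha$ on $Y$ in the class $a_{\lambda'}$ which, near the $i$-th component of $Z$, equals
\[dd^cu,\qquad u=\lambda_i'\log\rho+\pi|z|^2 .\]

Let $T\neq0$ be a closed positive current on $X$. Near $P$ it has a plurisubharmonic potential, so it pulls back to a closed positive current on $Y$. Let $\tilde T$ be the part of the pull-back off $Z$. It is closed by the Skoda--El Mir theorem. We have $a_{\lambda''}\cdot\tilde T\geq0$, and $a\cdot\tilde T=a\cdot T>0$ because $a$ is a taming class. Since $a_{\lambda'}$ lies strictly between $a$ and $a_{\lambda''}$,
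\[\int_{X\setminus P}\alpha\wedge T=a_{\lambda'}\cdot\tilde T>0 .\]
Lemma \ref{duality} now gives a form on $X\setminus P$, in the class $a$, which tames $J$ and equals $dd^cu$ near each centre.

\medskip\noindent\emph{Step 5: filling in the domain.} Work at one centre, and choose $\lambda_i<\mu<\lambda_i'$. Apply Lemma \ref{radial} with $\theta=1$ near $D(w,\lambda_i)$ and $\theta\to\infty$ as $\ell\to\mu$. We obtain a $T^2$-invariant K\"ahler form on $\CC^2$. It has an invariant potential $v$ equal to $\pi|z|^2$ near $D(w,\lambda_i)$. The derivative of $v(r\cdot z)$ in $\log r$ is the moment map $2w\,\ell\circ\Psi^{-1}$, so it is less than $2w\mu$. Put
\[v_s(z)=v(s^{-1}\cdot z)+2w\mu\log s-A .\]

For a large constant $A$, independent of $s\leq1$, we have $v_s<u-1$ near a fixed small sphere about the centre. Near $s\cdot D$ we have $v_s\geq2w\mu\log s-A$ and $u\leq2w\lambda_i'\log s+O(1)$. So $v_s>u+1$ there when $s$ is small.

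Inside the sphere, replace $u$ by the regularized maximum \cite{Dem} of $u$ and $v_s$. Doing this at each centre gives a smooth form on $X$, in the class $a$, which tames $J$ and equals $\omega^s$ near $s\cdot D$. It lies in $\cS$ by convexity. Thus $J\in\cP(s)$.
\end{proof}

The space $\cY$ fibres over the contractible space of tame structures. So it is weakly equivalent to a frame bundle over a configuration space of points, and in particular it is connected. For $D=\coprod B(c_i)$ that configuration space has fundamental group
\[\Pi=\begin{cases}P_k(\Sigma)\times\pi_1(\Sigma)^{n-k}&\text{in type (R)},\\ \pi_1(X)^n&\text{in type (N)}.\end{cases}\]
This is because the fibres of the ruling are simply connected, and collisions of points have codimension four.

\begin{cor}\label{pione}
The space $\Emb(\coprod B(c_i))$ is connected. The quotient of its fundamental group by the loops of unitary reparametrizations is $\Pi$.
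\end{cor}

\section{The symplectic mapping class group}

We use two standard facts.
\begin{enumerate}
\item[(a)] Two collections of disjoint exceptional spheres in the same classes are Hamiltonian isotopic. The isotopy can be chosen to match given symplectic parametrizations of neighbourhoods \cite{Mc1,LP,LW}.
\item[(b)] Except in $\CC P^2\#\overline{\CC P}{}^2$, an exceptional class of least area is represented by a unique embedded $J$-sphere for every tame $J$ \cite[Lemma 1.2]{Pin}. Consequently, the group of symplectomorphisms fixing this class is weakly equivalent to the subgroup acting unitarily near one such sphere \cite[\S2]{LP}.
\end{enumerate}

\subsection{Pushing balls and blowing down}

Let $G_c$ be the group of symplectomorphisms of $X$ which act trivially on $H_2$ and are the identity near the balls. By isotopy extension and Corollary \ref{pione}, the sequence
\begin{equation}\label{les}
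\pi_1\Emb\bigl(\textstyle\coprod B(c_i)\bigr)\to\pi_0G_c\to\Gamma(X)\to1
\end{equation}
is exact. Elements of $G_c$ lift to $M$, and $\pi_0G_c\to\Gamma(M)$ is onto by (a). A loop of unitary reparametrizations has trivial image in $\Gamma(M)$, since the rotations extend over the exceptional spheres. We obtain a homomorphism
\[\Push:\Pi\to\Gamma(M).\]

Let $M_j$ be the blow-up of $X$ at the first $j$ balls. The class $E_j$ has least area in $M_j$. So (b) defines a blow-down homomorphism from the mapping classes of $M_j$ fixing $E_j$ to those of $M_{j-1}$. On maps which are the identity near the exceptional sphere, it is extension by the identity. Let $b:\Gamma(M)\to\Gamma(X)$ be the composite.

In type (R) we need one more homomorphism. All $2k$ exceptional classes of $M_k$ have area $\frac12$. By (b), each tame $J$ determines a union $\Phi(J)$ of $k$ disjoint pairs of spheres, with the two spheres of a pair meeting once. This union varies continuously with $J$. Since the space of $J$ is contractible, $\Symp(M_k)$ acts by outer automorphisms on $\pi_1(M_k\setminus\Phi(J))$, permuting the oriented meridians.

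A tame structure on $X$ which is standard near the balls lifts to a tame $J$ on $M_k$ \cite{MP}. For this $J$, the complement of $\Phi(J)$ is a sphere bundle over $\Sigma\setminus\{p_1,\dots,p_k\}$. The Dehn--Nielsen--Baer theorem \cite{FM} gives
\[\beta:\pi_0\Symp(M_k)\to\Mod(\Sigma;p_1,\dots,p_k),\]
where the marked points may be permuted. By blowing down, we extend $\beta$ to the mapping classes of $M$ which fix $E_{k+1},\dots,E_n$.

Along a loop in $\cE(\coprod B(c_i))$, the set $\Phi$ is the preimage of the fibres through the first $k$ centres. So $\beta\circ\Push$ is the projection to $P_k(\Sigma)$ followed by the point-pushing map. The latter is injective \cite{FM}.

\begin{prop}\label{exact}
In both types, the sequence
\[1\to\Pi\xrightarrow{\ \Push\ }\Gamma(M)\xrightarrow{\ b\ }\Gamma(X)\to1\]
is exact. In particular Theorem \ref{Ngroup} holds.
\end{prop}

\begin{proof}
By \eqref{les}, it remains to show that $\Push$ is injective. In type (R) with $n=k$, this follows from the description of $\beta\circ\Push$.

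Otherwise we argue by induction on $n$. Blowing down $E_n$ corresponds to forgetting the last point. So an element $\gamma$ of the kernel lies in the last factor $\pi_1(X)$ of $\Pi$. It is realized by an isotopy of $M_{n-1}$ which carries the last ball around $\gamma$.

By (b), the end of this isotopy can be joined to the identity through maps acting unitarily on that ball. We obtain a loop of diffeomorphisms of $M_{n-1}$ along which the centre of the ball traces $\gamma$. By Gottlieb's theorem \cite{Got}, such a class is central, and is trivial if the Euler number is non-zero. In type (R) the centre of $\pi_1$ is trivial. In type (N) the Euler number is positive. Hence $\gamma=1$.
\end{proof}

\subsection{Ruled manifolds}

For large base area, the next statement is essentially McDuff's description of the limiting group \cite{Mc3}. Proposition \ref{nef} removes the condition on the area.

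\begin{prop}\label{minimal}
In type (R) there is an exact sequence
\[1\to H^1(\Sigma;\ZZ/2)\to\Gamma(X)\to\Mod(\Sigma)\to1.\]
\end{prop}

\begin{proof}
Let $\cD$ be the group of diffeomorphisms of $X$ acting trivially on $H_2$. Let $\cA$ be the space of $J$ tamed by a symplectic form which induces the given orientation and is positive on $F$. All such forms are ruled with fibre class $F$ \cite{LM}, and they have canonical class $K$. Let $\cA_a\subset\cA$ be the open set of $J$ tamed by a form in the class $a$. By convexity and Moser's theorem, $\Gamma(X)$ is the fundamental group of the homotopy quotient of $\cA_a$ by $\cD$.

Apply Section \ref{curves} with $P=\emptyset$. A member $J$ of a generic family in $\cA$ with at most two parameters has no negative curves, since a curve of genus at most one is a fibre. If $\sigma$ tames $J$, Proposition \ref{nef} applies to $a-\varepsilon[\sigma]$ for small $\varepsilon$. Hence $a$ is positive on non-zero closed positive currents, and $J\in\cA_a$ by Lemma \ref{duality}. The inclusion $\cA_a\subset\cA$ is thus $2$-connected, and we may replace $\cA_a$ by $\cA$.

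Each $J\in\cA$ determines a fibration by oriented spheres in the class $F$. These fibrations form one orbit of $\cD$. The structures inducing the given orientation and making a given fibration holomorphic form a contractible space, and they are all tamed, by Thurston's construction. So $\Gamma(X)$ is $\pi_0$ of the fibre-preserving subgroup of $\cD$.

This subgroup maps onto $\Diff^+(\Sigma)$, whose components are contractible. The kernel is the gauge group. Since $\Diff^+(S^2)\simeq SO(3)$ and $\pi_2SO(3)=0$, the group of components of the gauge group is $H^1(\Sigma;\ZZ/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rgroup}]
The action on $H_2$ has image $W$ and is generated by Dehn twists \cite[Theorem 1.8]{LW}. Dehn twists act trivially on $\pi_1$. By Propositions \ref{exact} and \ref{minimal}, the map to $\Mod(\Sigma)\times W$ is therefore onto, and its kernel $\Gamma^0$ is an extension
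\[1\to\Pi\to\Gamma^0\to H^1(\Sigma;\ZZ/2)\to1.\]
It is enough to find a retraction $r:\Gamma^0\to\Pi$.

The first component of $r$ is $\beta$, which maps $\Gamma^0$ to $P_k(\Sigma)$ by the Birman sequence. For the others, fix a lift $\tilde E_i$ of each exceptional sphere to the universal cover $\tilde M$. The translates of these lifts are disjoint and have square $-1$, so they are linearly independent in $H_2(\tilde M)$.

Since $\pi_1(\Sigma)$ has trivial centre, a representative $f$ of a class in $\Gamma^0$ has a unique lift commuting with the deck group. By (a), this lift sends $[\tilde E_i]$ to a translate $[\gamma_i\tilde E_i]$. With the usual ordering convention, $f\mapsto\gamma_i$ is a homomorphism. On $\Push(\Pi)$ it records the loop traced by the $i$-th ball. The $\gamma_i$ with $i>k$ are the remaining components of $r$.
\end{proof}

\section{Uniqueness of Lagrangian spheres}\label{spheres}

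Throughout this section $c_i=c_j=c$ with $i\neq j$. We call the balls with index different from $i$ and $j$ the \emph{other balls}.

\subsection{Spheres from ellipsoids}

Consider the toric orbifold with moment image
\[\{(\mu_1,\mu_2):\ \mu_1,\mu_2\geq0,\ \ \mu_1/2+\mu_2\geq c\}.\]
Its only singular point lies over $(0,c)$ and is modelled on $\CC^2/{\pm1}$. A punctured neighbourhood of this point is symplectomorphic to a neighbourhood of the zero section of $T^*S^2$, with the zero section removed. Inserting the zero section gives a smooth symplectic manifold with a Lagrangian sphere $L_0$. Let $N_\varepsilon$ be the part on which $\mu_1/2+\mu_2\leq(1+\varepsilon)c$.

Near its boundary, $N_\varepsilon$ agrees with the ellipsoid $D_\varepsilon=D(2,(1+\varepsilon)c)$. By the theorem of Gromov and McDuff \cite{Gro,Mc1}, it is a blow-up of $D_\varepsilon$ relative to the boundary. Since $b_2(N_\varepsilon)=2$, two balls $B'$ and $B''$ are blown up. Their classes satisfy $[L_0]=E'-E''$, so they have the same capacity, which is $c$ by comparing volumes. The space of embeddings of a ball in an open ellipsoid is connected \cite{Mc4}. So we may take $B''$ to be the concentric ball $B(c)\subset D_\varepsilon$.

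Call an embedding $\phi:D_\varepsilon\to X$ \emph{adapted} if it avoids the other balls and carries $B'$ and $B''$ to the $i$-th and $j$-th balls, respecting parametrizations. It induces an embedding of $N_\varepsilon$ in $M$, and so a Lagrangian sphere $L_\phi$ in the class $E_i-E_j$.

\begin{lemma}\label{normal}
Let $L\subset M$ be a Lagrangian sphere in the class $E_i-E_j$. For every sufficiently small $\varepsilon$, $L$ is Hamiltonian isotopic to $L_\phi$ for some adapted $\phi:D_\varepsilon\to X$.
\end{lemma}

\begin{proof}
Perform the symplectic cut along the boundary of a small Weinstein neighbourhood of $L$. The outer piece $M'$ is a symplectic deformation of $M$, and it contains a symplectic $(-2)$-sphere $S$ in the class $E_i-E_j$; see \cite[\S2.2]{BLW}. The symplectic classes of $M$ and $M'$ agree on the orthogonal complement of $S$. So if $S$ has area $2h$, then $E_j$ has area $c-h$ in $M'$.

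Exceptional classes pairing non-negatively with $S$ have embedded representatives for a generic $J$ making $S$ holomorphic \cite[Theorem 1.2.7]{MO}. We thus obtain disjoint exceptional spheres in the classes $E_l$, $l\neq i$. The sphere in the class $E_j$ meets $S$ once transversally, and the rest miss $S$. After an isotopy, the former coincides near $S$ with a fibre of the standard disc bundle over $S$.

By the symplectic neighbourhood theorem, the union of these two spheres has a toric neighbourhood. Its moment image is a neighbourhood of the two bounded edges of the polygon above, after the singular corner has been cut off at height $h$. Undoing the cut gives, for small $\varepsilon$, an embedding of $(N_\varepsilon,L_0)$ in $(M,L)$ which misses the spheres in the classes $E_l$, $l\neq i,j$.

The two exceptional spheres of $N_\varepsilon$ lie in the classes $E_i$ and $E_j$. By (a), a Hamiltonian isotopy takes all $n$ spheres, with parametrized neighbourhoods, to the standard ones. Blowing down gives $\phi$.
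\end{proof}

Let $\Pi_i\subset\Pi$ be the kernel of the map forgetting the $i$-th point. It is $\pi_1(X)$, except in type (R) with $c=\frac12$. In that case it is the free group
\[\pi_1\bigl(\Sigma\setminus\{p_l:l\neq i\},\,p_i\bigr).\]

\begin{prop}\label{transitive}
The class $E_i-E_j$ contains a Lagrangian sphere, and $\Push(\Pi_i)$ acts transitively on the Hamiltonian isotopy classes of such spheres.
\end{prop}

\begin{proof}
Let $R$ be the union of the other balls. Take $\varepsilon$ so small that $D_\varepsilon\sqcup R$ is a domain of the second kind. In type (R) with $c<\frac12$, require also that $(1+\varepsilon)c<\frac12$. Then $D_\varepsilon\sqcup R$ and $B''\sqcup R$ have the same space $\cY$, and the maps to $\cY$ commute with restriction.

By Theorem \ref{packing}, $\Emb(D_\varepsilon\sqcup R)$ is non-empty and connected, and its fundamental group maps onto
\[\pi_1\cY\cong\pi_1\Emb(B''\sqcup R).\]
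Hence the fibre of the restriction map $\Emb(D_\varepsilon\sqcup R)\to\Emb(B''\sqcup R)$ is connected. Since ball packings form a connected space, adapted embeddings exist, and so do the spheres $L_\phi$.

By Lemma \ref{normal}, any two spheres in the class are Hamiltonian isotopic to $L_\phi$ and $L_{\phi'}$ for a common $\varepsilon$. Join $\phi$ to $\phi'$ by a path $\phi_t$ in the fibre above. Extend the path to a Hamiltonian isotopy of $X$ which fixes every ball except the $i$-th. The $i$-th ball traces the loop $\phi_t|_{B'}$. So the end of the isotopy lifts to a representative of $\Push(\gamma)$ with $\gamma\in\Pi_i$, and this lift takes $L_\phi$ to $L_{\phi'}$.

Finally, the action on Hamiltonian isotopy classes is well defined, because every Lagrangian isotopy of a sphere is Hamiltonian.
\end{proof}

\subsection{Proof of Theorems \ref{Rspheres}(1) and \ref{Nspheres}}

Here $\Pi_i=\pi_1(X)$. A lift of $L_\phi$ to $\tilde M$ has class $[\tilde E_i]-[\tilde E_j]$, where the two exceptional spheres are taken in one lift of $N_\varepsilon$. A lift of $\Push(\gamma)L_\phi$ has class $[\gamma\tilde E_i]-[\tilde E_j]$.

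Homotopic spheres have lifts whose classes differ by a deck transformation. The translates of $\tilde E_i$ and $\tilde E_j$ are linearly independent. So $\Push(\gamma)L_\phi$ and $\Push(\gamma')L_\phi$ are homotopic only if $\gamma=\gamma'$. Together with Proposition \ref{transitive}, this proves both statements. \qed

\subsection{Proof of Theorem \ref{Rspheres}(2)}

Now $M$ has type (R) and $c=\frac12$. We read off the arc from the Dehn twist $\tau_L$.

\begin{lemma}\label{half}
For a Lagrangian sphere $L$ in the class $E_i-E_j$, the class $\beta(\tau_L)$ is a half twist $\sigma$ about an arc from $p_i$ to $p_j$. Moreover $\sigma^2\in\Pi_i$, and $\tau_L^2=\Push(\sigma^2)$ in $\Gamma(M)$.
\end{lemma}

\begin{proof}
By Lemma \ref{normal} we may assume $L=L_\phi$. For the first assertion we can then blow down the spheres of area less than $\frac12$, and assume $M=M_k$. The symplectic class is $-\frac12K+\nu F$ for some $\nu\in\RR$.

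There is a symplectic sphere in the class $F$ disjoint from $L$ \cite[Theorem 1.1]{LW}. Inflating along it increases $\nu$. This changes neither $\tau_L$ nor the areas of the exceptional classes, so it does not change $\beta(\tau_L)$. We may thus assume that $\nu$ is a large integer. By Proposition \ref{transitive}, it suffices to find one sphere in the class with the required property.

Give $X$ a holomorphic ruling, and choose local coordinates $(z,y)$ with $z$ pulled back from the base. For small $s\in\CC$, blow up the subscheme $\{z^2=s,\ y=0\}$, together with $k-2$ fixed points in distinct other fibres. This is a family of surfaces with smooth total space. The map to the $s$-disc has one critical point, near which it is $s=z^2-yy'$. The class $-K$ is ample on each fibre of the ruling, so $-K+2\nu F$ polarizes the family when $\nu$ is large.

After scaling, a smooth member is symplectomorphic to $M_k$, with the two moving points giving $E_i$ and $E_j$. This follows from the uniqueness of ruled forms \cite{LM} and Corollary \ref{pione}. The monodromy around $s=0$ is the Dehn twist along a vanishing sphere in the class $\pm(E_i-E_j)$ \cite{Sei}. The set $\Phi$ consists of the singular fibres, and two of these lie over $z=\pm\sqrt s$. So $\beta$ sends the monodromy to a half twist.

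We return to $M$. The element $\sigma^2$ is the push of $p_i$ once around $p_j$, so it lies in $\Pi_i$. The map $\tau_L^2$ is supported in $N_\varepsilon$ and acts trivially on homology. Fact (a) holds in $N_\varepsilon$ with compact support, since the maximum principle keeps the holomorphic spheres away from the convex boundary. So $\tau_L^2$ is isotopic, within $N_\varepsilon$, to a map which is the identity near the two exceptional spheres. The blow-down of this map has compact support in an ellipsoid, and is isotopic to the identity by Gromov's theorem \cite{Gro}.

Thus $b(\tau_L^2)=1$, and $\tau_L^2\in\Push(\Pi)$ by Proposition \ref{exact}. We identify it using the retraction $r$. Its first component is $\sigma^2$. The other components vanish, because $\tau_L^2$ is smoothly isotopic to the identity \cite{Sei}.
\end{proof}

A half twist determines its arc up to isotopy. So Lemma \ref{half} defines a map from Hamiltonian isotopy classes of spheres to isotopy classes of arcs. This map is $\Pi_i$-equivariant.

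The group $\Pi_i$ acts transitively on spheres, by Proposition \ref{transitive}. It acts transitively on arcs, since $p_i$ can be slid along any arc into a small disc about $p_j$. It remains to compare stabilizers.

An element of $\Pi_i$ which fixes the arc of $L$ commutes with $\sigma^2$. In the free group $\Pi_i$, the element $\sigma^2$ is a loop around a puncture and is not a proper power. So its centralizer is the cyclic group it generates. Since $\Push(\sigma^2)=\tau_L^2$ preserves $L$, the two stabilizers agree. \qed

\begin{cor}
In type (R), homotopic Lagrangian spheres are smoothly isotopic. If $c_i=c_j=\frac12$, each such smooth isotopy class in $E_i-E_j$ contains infinitely many Hamiltonian isotopy classes.
\end{cor}

\begin{proof}
By Theorem \ref{Rspheres}(1) we may assume $c=\frac12$. The computation in $\tilde M$ shows that $\Push(\gamma)L$ is homotopic to $L$ only if $\gamma$ lies in the kernel of $\Pi_i\to\pi_1(\Sigma)$. This kernel is generated by the loops around the punctures and their conjugates. By Lemma \ref{half} these push to squared Dehn twists, which are smoothly trivial. The kernel is free of infinite rank, so the cyclic stabilizer of $L$ has infinite index in it.
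\end{proof}

\subsection{Some remarks}\label{remarks}

\subsubsection{The hypotheses}

The bound in type (N) enters only through Lemma \ref{negative}, where it gives positive area to the $(-1)$-tori that occur in two-parameter families. In type (R), the condition $g\geq2$ rules such tori out. Shevchishin and Smirnov \cite{ShS} showed that these tori do produce new mapping classes in a blown-up ruled surface over the torus. Rational manifolds with ten or more blow-ups contain such tori as well, and our argument does not decide what they contribute.

\subsubsection{Smoothly trivial classes}

In type (R) with $k\leq1$, every non-trivial element of $\Push(\Pi)$ acts non-trivially on $H_2(\tilde M)$, and so is not homotopic to the identity. This should be kept in mind when comparing with \cite{BL}, which works inside $\Diff_0(M)$. For $k\geq2$ the smoothly trivial classes include the squared Dehn twists, and Lemma \ref{half} shows that these have infinite order.

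\subsubsection{Manifolds with $b^+>1$}

Proposition \ref{nef} needs holomorphic curves through generic points. These are not available when $b^+>1$. We do not know whether Theorem \ref{Nspheres} holds there, even for small blow-ups of the four-torus.

\end{document}
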